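\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{observation}[lemma]{Observation}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}{\mathsf{ST}}
\newcommand{\gain}{\mathsf{gain}}
\newcommand{\net}{\mathsf{net}}
\newcommand{\pa}{\mathsf{par}}
\newcommand{\dist}{\operatorname{dist}}

\title{Recourse Complexity of the Dynamic Steiner Tree Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the dynamic Steiner Tree problem, terminals of a metric space are inserted and deleted one at a time. An algorithm must keep a cheap tree containing the current terminals while changing few edges. The number of changes per update is its \emph{recourse}. Known algorithms with constant amortized recourse follow a minimum spanning tree of the requested points, so their competitive ratio is at least $2$. How much recourse is needed to do better?

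We show that the amortized recourse needed for ratio $1+\eps$ is $2^{\Theta(1/\eps)}$. Our first result is the lower bound, which holds even when the updates are known in advance. Our second and main result is a deterministic online algorithm that matches it, with no dependence on the number of points or on the distances. The algorithm tracks any given sequence of Steiner trees within factor $1+\eps$. Hence every offline $\alpha$-approximation yields an $(\alpha+\eps)$-competitive algorithm with constant amortized recourse, and ratio $\ln 4+\eps$ is achievable in polynomial time. Finally, we show that amortization is necessary: for some constant $\eps_0>0$, ratio $1+\eps_0$ can force $\Omega(n)$ changes after a single insertion in an $n$-point metric.
\end{abstract}

\section{Introduction}

In the dynamic Steiner Tree problem, we are given a metric $w$ on a set $V$ of points, and a set $T\subseteq V$ of \emph{terminals} that changes by one insertion or deletion at a time. After each update we must hold a tree that contains $T$ and may contain other points of $V$. The tree should be cheap compared with the current optimum, and it should differ from the previous tree in few edges. Imase and Waxman \cite{IW91} introduced the problem. They showed that logarithmic ratios are unavoidable if edges are never rearranged, and that $O(t^{3/2})$ changes over $t$ updates suffice for a constant ratio.

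Later work reduced the recourse to a constant. For insertions only, Megow, Skutella, Verschae and Wiese \cite{MSVW16} obtained ratio $2+\eps$ with $O_\eps(1)$ amortized recourse. Gu, Gupta and Kumar \cite{GGK16} sharpened this bound, and obtained a constant ratio with one swap per insertion. With both insertions and deletions, Gupta and Kumar \cite{GK14} obtained ratio $4$ with constant amortized recourse. {\L}\k{a}cki, O\'cwieja, Pilipczuk, Sankowski and Zych \cite{LOPSZ15} obtained ratio $2+\eps$ with recourse logarithmic in the aspect ratio of the metric. Recent work treats Steiner forest \cite{LMST26} and updates to the edges of a graph \cite{GHMY26}.

These algorithms for terminal updates use only points that have been terminals at some time. Such an algorithm cannot beat factor $2$, even when the terminals are the leaves of a star. Offline, factor $2$ was beaten long ago \cite{Zel93}, and $\ln 4+\eps<1.39$ is achievable in polynomial time \cite{BGRS13,TZ22}. But rerunning an offline algorithm after an update may change every edge. To our knowledge, it has remained open whether any ratio below $2$ is compatible with constant amortized recourse, even for insertions only and with unlimited computation.

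The same barrier arises when one wants to estimate the cost of a static instance with few distance queries. Chen, Khanna and Tan \cite{CKT23} overcame it in that setting. They fix a spanning tree on the terminals and consider the clusters formed by its edges below each weight. They then look for the savings offered by Steiner points at each weight level separately, and show that savings at well-separated levels add up. We use this idea to determine the recourse of the dynamic problem.

\subsection{Our Results}

Our first result shows that the recourse must grow exponentially as the ratio approaches $1$.

\begin{theorem}\label{thm:lower}
For every $0<\eps\le 1/12$, there is a metric on which every $(1+\eps)$-competitive algorithm has amortized recourse at least $2^{1/(4\eps)-6}$, even if it knows all updates in advance.
\end{theorem}

The instance consists of two copies of the weighted binary tree of Borchers and Du \cite{BD97}, glued along their leaves. The query lower bound of \cite{CKT23} duplicates the internal nodes of this tree in order to hide them. Here the duplicates form two rival solutions, and two updates decide which of them must be used.

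Our main result is a matching algorithm. We state it as a reduction to the offline problem.

\begin{theorem}\label{thm:main}
For every $0<\eps\le 1$, there is a deterministic polynomial-time online algorithm with the following guarantee. Suppose that the $t$-th update comes with an arbitrary tree $R_t$ containing the current terminals. Then the algorithm maintains a tree $H_t$ containing the current terminals, with $w(H_t)\le(1+\eps)\,w(R_t)$ for all $t$, and its amortized recourse is $2^{O(1/\eps)}$.
\end{theorem}

Taking $R_t$ to be optimal gives ratio $1+\eps$, so the bound $2^{\Theta(1/\eps)}$ is tight. Taking $R_t$ from \cite{TZ22} gives ratio $\ln4+\eps$ in polynomial time. Conversely, a dynamic algorithm solves the offline problem when the terminals are inserted one by one. So constant amortized recourse costs nothing, beyond $\eps$, in the ratio achievable in polynomial time.

The algorithm maintains a spanning tree by edge swaps, and splits its edge weights into bands of $O(1/\eps)$ consecutive powers of two. For each band it stores a set of extra edges, through Steiner points, that makes some tree edges of that band unnecessary. The estimator of \cite{CKT23} needs only a constant fraction of the savings, whereas we need all but $\eps$ times the optimum. Our main tool is a theorem that cuts any Steiner tree into pieces, one per band, at a loss that depends only on the spanning tree. The band boundaries can therefore be placed and maintained without regard to $R_t$, which may change arbitrarily from one update to the next.

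Our last result shows that Theorem~\ref{thm:main} has no worst-case analogue.

\begin{theorem}\label{thm:worst}
There is a constant $\eps_0>0$ such that, for infinitely many $n$, there are an $n$-point metric and a sequence of insertions on which every $(1+\eps_0)$-competitive algorithm changes $\Omega(n)$ edges after some single insertion.
\end{theorem}

The proof adapts the expander argument that de Berg, Sadhukhan and Spieksma \cite{BSS23} used for independent set and dominating set.

Table~\ref{tab} summarizes the amortized bounds. We do not determine the best ratio with constant worst-case recourse, or the best dependence on $\eps$ when there are only insertions.

\begin{table}[h]
\centering
\begin{tabular}{llll}
\hline
Updates & Ratio & Amortized recourse & Reference\\ \hline
insertions & $2+\eps$ & $O_\eps(1)$ & \cite{MSVW16,GGK16}\\
insertions and deletions & $4$ & $O(1)$ & \cite{GK14}\\
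insertions and deletions & $2+\eps$ & $O_\eps(\log(\text{aspect ratio}))$ & \cite{LOPSZ15}\\
insertions and deletions & $\ln4+\eps$ & $2^{O(1/\eps)}$ & Theorem~\ref{thm:main}\\
insertions and deletions & $1+\eps$ & $2^{\Theta(1/\eps)}$ & Theorems~\ref{thm:lower} and \ref{thm:main}\\ \hline
\end{tabular}
\caption{Competitive ratio and recourse. The last row uses an exact offline solver.}\label{tab}
\end{table}

\paragraph{Organization.} Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:lower}, \ref{sec:alg} and \ref{sec:worst} prove Theorems~\ref{thm:lower}, \ref{thm:main} and \ref{thm:worst}, respectively. Appendix~\ref{apd} analyzes the spanning tree used by the algorithm.

\section{Preliminaries}\label{sec:prelim}

Let $(V,w)$ be a finite metric space in which distinct points have positive distance. An edge is a pair of distinct points. We identify a graph with its edge set $F$, write $w(F)$ for its total weight, and write $F_{<\theta}$ for the set of its edges of weight less than $\theta$. For $T\subseteq V$, we denote by $\st(T)$ the minimum weight of a tree containing $T$.

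The terminal set starts empty. Let $T_t$ be the terminal set and $H_t$ the tree of the algorithm after $t$ updates. The algorithm is \emph{$\alpha$-competitive} if $w(H_t)\le\alpha\cdot\st(T_t)$ always holds. It has \emph{amortized recourse} $C$ if $\sum_{i\le t}|H_i\triangle H_{i-1}|\le Ct$ for every update sequence and every $t$.

For a spanning tree $B$ on a set $U$, the connected components of $(U,B_{<\theta})$ are called \emph{$\theta$-clusters}. We say that $B$ is \emph{stable} if, for all $u,v\in U$, every edge on the $u$-$v$ path of $B$ has weight at most $2w(u,v)$.

We use two standard facts about a minimum spanning forest of a graph $G$.
\begin{itemize}
\item[(F1)] Its number of edges of weight at least $\theta$ is the number of components of $G_{<\theta}$ minus the number of components of $G$.
\item[(F2)] If ties are broken by a fixed order, then inserting or deleting one edge of $G$ changes at most two edges of the forest.
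\end{itemize}

\section{A $2^{\Omega(1/\eps)}$ Lower Bound for Ratio $1+\eps$}\label{sec:lower}

This section proves Theorem~\ref{thm:lower}. We build two terminal sets that are two updates apart, and show that their near-optimal trees differ in exponentially many edges.

Let $d=\lfloor1/(4\eps)\rfloor-1\ge2$ and $N=2^d$. Let $\rho$ be the complete binary tree of depth $d$, with leaf set $L$. Each leaf edge has weight $1$. For $1\le j\le d-1$, the edge from a node of depth $j$ to its parent has weight $2^{d-1-j}$. Then $\rho$ has weight $W=(d+1)N/2$. Moreover, the distance from an internal node to a leaf below it is half the number of leaves below it.

Let $G$ consist of two copies $\rho_1,\rho_2$ of $\rho$ that share their leaves and are otherwise disjoint. Let $r_1,r_2$ be their roots, and let $w$ be the shortest-path metric of $G$.

\begin{claim}\label{clm:rigid}
Let $J$ be a connected subgraph of $G$ that contains $L\cup\{r_1\}$ and has weight at most $W+N/8$. Then $J$ contains at least $3N/4$ leaf edges of $\rho_1$ and at most $3N/8$ leaf edges of $\rho_2$.
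\end{claim}
\begin{proof}
Take a spanning tree of $J$ and direct it away from $r_1$. Let $x$ be a non-root node of $\rho$. The copies of $x$ and of its descendants form a set that contains a leaf and avoids $r_1$. Only the two copies of the parent edge of $x$ leave this set. So at least one of these copies is in the spanning tree and points downward, and we \emph{designate} one that does. The designated edges have total weight $W$. Hence the remaining edges of $J$, including all upward edges, have weight at most $N/8$.

Let $f$ be the number of leaves whose incoming edge is in $\rho_2$. From each such leaf, follow incoming edges backward until another leaf is reached. This gives a directed leaf-to-leaf path in $\rho_2$, which first ascends and then descends. Group these $f$ paths by their starting leaf. Paths in different groups share no internal node, since every vertex has at most one incoming edge.

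Consider one group, and let $y$ be the highest node reached by its paths. All its paths end at leaves below $y$. So the ascent to $y$ has weight at least half the size of the group. Summing over the groups gives $f/2\le N/8$, that is, $f\le N/4$.

Thus at least $3N/4$ leaves are entered through $\rho_1$. Among the leaf edges of $\rho_2$ in $J$, at most $f\le N/4$ are designated, and at most $N/8$ are not.
\end{proof}

\begin{observation}\label{obs:paths}
Any two vertices of $G$ are joined by a shortest path with at most two leaf edges of $\rho_2$.
\end{observation}
\begin{proof}
Take a shortest path. If it visits two or more leaves, replace the part between its first and last leaf by the path of $\rho_1$ between them. The length does not increase, because the replaced part projects to a walk of the same length in $\rho$.
\end{proof}

We now complete the proof of Theorem~\ref{thm:lower}. Fix one path as in Observation~\ref{obs:paths} for each pair of points. For a tree $H$ in the metric, let $J(H)$ be the union of the paths of its edges. For $i\in\{1,2\}$, let $H^i$ be any $(1+\eps)$-approximate Steiner tree for $L\cup\{r_i\}$. Since $\eps(d+1)\le1/4$,
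\[
w(J(H^i))\le(1+\eps)W\le W+N/8.
\]
By Claim~\ref{clm:rigid} and symmetry, $J(H^2)$ has at least $3N/4$ leaf edges of $\rho_2$, while $J(H^1)$ has at most $3N/8$. Each edge of $H^2\setminus H^1$ supplies at most two of them. Hence $|H^2\setminus H^1|\ge3N/16$.

Insert $L\cup\{r_1\}$, and then alternate between $L\cup\{r_1\}$ and $L\cup\{r_2\}$ forever. Each switch takes two updates and forces $3N/16$ changes. So the amortized recourse is at least $3N/32\ge2^{1/(4\eps)-6}$.

\section{An Algorithm with $2^{O(1/\eps)}$ Amortized Recourse}\label{sec:alg}

This section proves Theorem~\ref{thm:main}. Section~\ref{sec:main} describes and analyzes the algorithm, assuming a decomposition theorem that is proved in Section~\ref{sec:decomp}.

\subsection{The Algorithm and Its Analysis}\label{sec:main}

\subsubsection*{Overview of the algorithm}

Suppose first that all distances are $1$ or $2$. Then one update changes the optimum by $O(1)$, while the optimum is about $|T|$ or more. It suffices to patch the tree after each update and to recompute it after every $\eps|T|$ updates. In a general metric, one update can change the optimum by a constant factor while the tree has many light edges. So recomputation must be confined to a range of weights, as it is for dynamic weighted matching \cite{GP13}.

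To confine it, we follow \cite{CKT23} and measure savings against a spanning tree, which we call the \emph{backbone}. For each band of weights we keep an \emph{overlay}, a set of edges that lets us discard some backbone edges of the band. Its gain is the discarded weight minus its own weight. It depends on lighter backbone edges only through the clusters they form. As a result, the gains of different bands add up, and a change to the backbone harms only nearby bands. We replace an overlay only when the improvement, measured at the scale of its band, pays for the new edges.

Some savings are lost at the boundary between two bands. With fixed boundaries, an adversary could concentrate the instance there. We therefore keep each boundary at a weight near which the backbone is light, and move it when the backbone has changed enough.

We use the parameter $s=\lceil2^{27}/\eps\rceil$, and make no attempt to optimize constants. After each update, the algorithm performs the following three steps.

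\subsubsection*{Step 1. Updating the backbone}

We keep a set $U\supseteq T$ and a spanning tree $B$ on $U$. The points of $U\setminus T$ are called \emph{retired}. The tree changes by three \emph{elementary operations}. We may \emph{attach} a new leaf, or \emph{detach} a leaf. We may also make an \emph{exchange}, which adds an edge and removes another edge of the resulting cycle. Adding the first point of $U$ and removing its last point count as attaching and detaching without an edge.

If the update inserts a point that is not in $U$, we attach it to its nearest point of $U$. We then apply the following rules as long as possible.
\begin{itemize}
\item \emph{Swap.} Suppose the heaviest edge $e$ on the path of $B$ between some $u,v\in U$ has $w(e)>2w(u,v)$. Then exchange $e$ for $(u,v)$.
\item \emph{Evict.} Suppose a retired point $v$ has degree at most $s$, and let $(v,u)$ be its lightest edge. Exchange each other edge $(v,x)$ for $(u,x)$, and then detach $v$.
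\end{itemize}
In both rules, every edge on the cycle of an exchange has weight at most twice that of the removed edge. When the step ends, $B$ is stable and every retired point has degree more than $s$. In particular, $U$ is empty if $T$ is.

The swap rule is from \cite{IW91,GK14}, and retired points of high degree are kept in \cite{LOPSZ15}. The next lemma extends a bound of \cite{GK14} to our degree threshold. Its proof is in Appendix~\ref{apd}.

\begin{lemma}\label{lem:backbone}
During the first $t$ updates, Step 1 performs at most $(2s+3)t$ elementary operations.
\end{lemma}

\subsubsection*{Step 2. Updating the bands}

For each integer $m$, we keep a threshold $\theta_m\in\{2^{ms},2^{ms+1},\dots,2^{ms+s-1}\}$, initially $2^{ms}$. \emph{Band $m$} is the interval $[\theta_m,\theta_{m+1})$. We measure the cost of placing a threshold at $\theta$ by
\[
\lambda(\theta)=\sum_{e\in B}\varphi(w(e),\theta),\qquad\text{where }\varphi(x,\theta)=\min\{\theta,\;x^2/\theta\}\le x.
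\]
Let $I_m=[2^{(m-1)s},2^{(m+2)s})$, an interval that contains bands $m-1$ and $m$. Let $B^m$ be the set of edges of $B$ with weight in $I_m$, and let $\lambda_m(\theta)=\sum_{e\in B^m}\varphi(w(e),\theta)$.

We keep two counters $X_m$ and $Y_m$, initially $0$. Whenever an edge with weight in $I_m$ enters or leaves $B$, its weight is added to $X_m$. In this step we \emph{reset} every index $m$ with $X_m>Y_m/s$. A reset chooses $\theta_m$ to minimize $\lambda_m(\theta_m)$ among its $s$ allowed values, and sets $Y_m=w(B^m)$ and $X_m=0$.

\begin{claim}\label{clm:bands}
After Step 2, $\sum_m\lambda(\theta_m)\le32\,w(B)/s$.
\end{claim}
\begin{proof}
Summing two geometric series gives $\sum_{i\in\mathbb Z}\varphi(x,2^i)\le4x$. So $\lambda_m(\theta_m)\le4Y_m/s$ held at the last reset of $m$, or initially. Now $X_m\le Y_m/s$, and hence $w(B^m)\ge Y_m/2$ and
\[
\lambda_m(\theta_m)\le4Y_m/s+X_m\le10\,w(B^m)/s.
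\]
Each edge lies in three of the sets $B^m$, so $\sum_m\lambda_m(\theta_m)\le30\,w(B)/s$.

If $w(e)\notin I_m$, then $w(e)$ and $\theta_m$ differ by a factor of at least $2^s$. The thresholds are distinct powers of two, so the terms $\varphi(w(e),\theta_m)$ of this kind sum to at most $4\cdot2^{-s}w(e)\le2w(e)/s$.
\end{proof}

\subsubsection*{Step 3. Updating the overlays}

Let $F$ be a set of edges on $V$. A set $Z$ of backbone edges with weights in band $m$ is \emph{redundant for $F$} if the two ends of each edge of $Z$ are connected in $(B_{<\theta_{m+1}}\setminus Z)\cup F$. We define
\[
\gain_m(F)=\max\{w(Z): Z\text{ is redundant for }F\text{ in band }m\}-w(F).
\]
This value is found by one minimum spanning forest computation, and $\gain_m(\emptyset)=0$.

For each $m$ we keep an overlay $F_m$, initially empty. Two rules adjust the overlays during the earlier steps.
\begin{itemize}
\item[(O1)] When a leaf $v$ with edge $e$ is detached, we add $e$ to each overlay $F_m$ that has an edge at $v$ and satisfies $w(e)<\theta_{m+1}$. After every detachment, we discard all components of overlays that contain no point of $U$.
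\item[(O2)] When $m$ is reset, we empty $F_{m-1}$ and $F_m$.
\end{itemize}

If $T$ is empty, then so are all overlays, and we output the empty tree. Otherwise we first extend $R_t$ to the retired points. Root $B$ at a terminal, and let each retired point choose the lightest of the edges to its children. It has at least $s$ children, so the chosen edges have weight at most $w(B)/s$. Following them downward from any retired point leads to a terminal. So $R_t$ and the chosen edges contain a tree $R$ with $U\subseteq V(R)$ and
\begin{equation}\label{eq:R}
w(R)\le w(R_t)+w(B)/s.
\end{equation}
We then apply the following theorem.

\begin{theorem}\label{thm:decomp}
Let $B$ be a stable spanning tree on $U$, let $R$ be a tree containing $U$, and let $(\theta_m)_{m\in\mathbb Z}$ be an increasing sequence of powers of two. Then $w(B)\le4w(R)$. Moreover, we can compute in polynomial time edge sets $C_m$, at most $|U|$ of them nonempty, such that every component of every $C_m$ contains a point of $U$, and
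\[
\sum_m\big(\gain_m(C_m)-\theta_m|C_m|\big)\ \ge\ w(B)-w(R)-2^{18}\sum_m\lambda(\theta_m).
\]
\end{theorem}

For each $m$ with $\gain_m(C_m)-\theta_m|C_m|\ge\gain_m(F_m)$, we \emph{accept} $C_m$, that is, we set $F_m=C_m$. Finally, let $\Gamma=B\cup\bigcup_mF_m$. This graph is connected, because every component of an overlay meets $U$. We output its minimum spanning tree $H_t$, with ties broken by a fixed order.

An overlay is emptied if its band has no backbone edge and $C_m=\emptyset$. So only $O(|U|)$ overlays are nonempty, and we store counters only for indices that some edge has affected. With Lemma~\ref{lem:backbone}, the total running time is polynomial.

\subsubsection*{Analysis of the cost}

\begin{claim}\label{clm:add}
$w(H_t)\le w(B)-\sum_m\gain_m(F_m)$.
\end{claim}
\begin{proof}
Let $Z_m$ be a heaviest redundant set for $F_m$, and let $\Gamma'=(B\setminus\bigcup_mZ_m)\cup\bigcup_mF_m$. Its weight is at most the right-hand side. We show that the ends of each edge of $Z_m$ are connected in $\Gamma'$, by induction over the finitely many $m$ with $Z_m\ne\emptyset$. They are connected by edges of $F_m$ and of $B_{<\theta_{m+1}}\setminus Z_m$. Each such edge is in $\Gamma'$ or in some $Z_{m'}$ with $m'<m$, which proves the inductive step.

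So $\Gamma'$ connects $U$. It also contains all overlays, and is therefore a connected spanning subgraph of $\Gamma$.
\end{proof}

After Step 3, we have $\gain_m(F_m)\ge\gain_m(C_m)-\theta_m|C_m|$ for all $m$. By Claims~\ref{clm:bands} and \ref{clm:add} and Theorem~\ref{thm:decomp},
\[
w(H_t)\le w(R)+2^{23}\,w(B)/s\le(1+2^{25}/s)\,w(R).
\]
From \eqref{eq:R} and $w(B)\le4w(R)$, we get $w(R)\le w(R_t)/(1-4/s)$. The choice of $s$ now gives $w(H_t)\le(1+\eps)\,w(R_t)$.

\subsubsection*{Analysis of the recourse}

We use the potential
\[
\Phi=\sum_m\frac{\gain_m(F_m)}{2^{ms}}.
\]
It starts at $0$, and accepting $C_m$ raises it by at least $|C_m|$. An edge in band $m$ has weight less than $4^s\cdot2^{ms}$, so $\Phi\le4^s|B|\le4^st$ after $t$ updates. The next two claims bound the decreases of $\Phi$.

\begin{claim}\label{clm:op}
An elementary operation, together with rule (O1), lowers $\Phi$ by at most $4\cdot4^s$.
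\end{claim}
\begin{proof}
Fix $m$. Let $Z$ be a heaviest redundant set for $F_m$ before the operation. Let $G$ be the multigraph formed by $B_{<\theta_{m+1}}$ and $F_m$. Adding an edge to $G$ keeps $Z$ redundant, so attaching a leaf does not lower $\Phi$.

Consider an exchange that removes $e$. If $w(e)\ge\theta_{m+1}$, then $G$ loses no edge. If $2w(e)<\theta_m$, then the rest of the cycle joins the ends of $e$ and avoids $Z$. In both cases $Z$ stays redundant. At most two bands remain, since $(w(e),2w(e)]$ contains only one power of two. In each of them we restore redundancy by removing at most one edge from $Z$. If $e\in Z$, we remove $e$. Otherwise, deleting $e$ splits at most one component of $G\setminus Z$ in two, and we remove an edge of $Z$ between the two parts if there is one. So $\Phi$ falls by at most $2\cdot4^s$.

Now consider detaching a leaf $v$ with edge $e$. If $w(e)\ge\theta_{m+1}$, then $G$ is unchanged. If $F_m$ has no edge at $v$, then $e$ is neither in $Z$ nor needed to connect the ends of an edge of $Z$. In the remaining case $e$ moves to $F_m$. Then $Z\setminus\{e\}$ is redundant, and the gain falls by at most $2w(e)$. Discarding components that avoid $U$ only raises the gain. Hence $\Phi$ falls by at most the sum of $2w(e)/2^{ms}$ over all $m$ with $w(e)<\theta_{m+1}$. This is a geometric series with ratio $2^{-s}$ and terms below $2\cdot4^s$.
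\end{proof}

\begin{claim}\label{clm:reset}
In total, the resets lower $\Phi$ by at most $6(s+1)8^s$ times the number of elementary operations.
\end{claim}
\begin{proof}
A reset of $m$ affects only bands $m-1$ and $m$, whose gains become $0$. The backbone edges of these bands lie in $B^m$, and $w(B^m)\le Y_m+X_m<(s+1)X_m$ just before the reset. So $\Phi$ falls by at most $(s+1)X_m/2^{(m-1)s}$. Each edge change counted in $X_m$ contributes less than $2^{(m+2)s}$ to it, and is therefore charged at most $(s+1)8^s$. An elementary operation changes at most two edges, and each change is counted for three indices.
\end{proof}

By Lemma~\ref{lem:backbone} and these claims, $\Phi$ falls by $O(s^28^st)$ in total during the first $t$ updates. So the accepted sets have $O(s^28^st)$ edges in total. An edge enters $\Gamma$ only through an elementary operation or an accepted set, since (O1) copies an edge that is already in $\Gamma$. Every edge that leaves $\Gamma$ entered it earlier. By (F2), the output changes $O(s^28^st)=2^{O(1/\eps)}\,t$ edges in total. This proves Theorem~\ref{thm:main}.

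\subsection{Proof of Theorem~\ref{thm:decomp}}\label{sec:decomp}

We split $R$ into paths, one for each point of $U$ other than a root. Each path receives a prize, equal to the weight of a backbone edge that it can replace. We discard unprofitable paths, and show that the lengths of the others are controlled by the weights of $B$. We then assign each remaining path to the band that contains its length. Sending every Steiner point to a nearby descendant terminal is the device used in \cite{BD97}, and the pairs that it defines form a witness tree in the sense of \cite{BGRS13,TZ22}.

\subsubsection*{Paths and prizes}

Root $R$ at a point $u_0\in U$, and repeatedly delete leaves outside $U$. For each vertex $x\notin U$ of $R$, choose a child on a shortest path from $x$ down to a point of $U$. The edges to chosen children partition the vertices of $R$ into \emph{chains}. Each chain has a point of $U$ at its bottom and no other point of $U$.

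Let $U'=U\setminus\{u_0\}$ and $u\in U'$. Let $x$ be the parent of the top vertex of the chain of $u$. We let $P_u$ be the path from $u$ up to $x$, and set $p(u)=w(P_u)$. The paths $P_u$ partition the edges of $R$.

We let $\pa(u)$ be the bottom of the chain containing $x$, and let $Q_u$ be the path of $R$ from $u$ to $\pa(u)$. It consists of $P_u$ and a possibly empty initial segment of $P_{\pa(u)}$. By the choice of children, that segment has weight at most $p(u)$. In particular, $w(u,\pa(u))\le2p(u)$.

Order $U$ by the depth of the tops of the chains, so that $u_0$ is first and $\pa(u)$ precedes $u$. Let $\beta(u,v)$ be the largest weight on the $u$-$v$ path of $B$. The \emph{prize} of $u\in U'$ is
\[
h(u)=\min\{\beta(u,v):v\text{ precedes }u\}.
\]
We write $n_B(\theta)$ for the number of edges of $B$ of weight at least $\theta$.

\begin{observation}\label{obs:prize}
A point $u\in U'$ is first in its $\theta$-cluster iff $h(u)\ge\theta$, and exactly $n_B(\theta)$ points of $U'$ have this property. Moreover, $\sum_{u\in U'}h(u)=w(B)$, and $h(u)\le\beta(u,\pa(u))\le4p(u)$.
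\end{observation}
\begin{proof}
Two points share a $\theta$-cluster iff $\beta<\theta$ holds for them. There are $n_B(\theta)+1$ clusters, and $u_0$ is first in one of them. Integrating the count over $\theta$ gives the sum. The last inequality holds because $B$ is stable.
\end{proof}

In particular, $w(B)\le4\sum_up(u)\le4w(R)$.

\subsubsection*{Discarding unprofitable paths}

For $K\subseteq U'$, let
\[
\net(K)=\sum_{u\in K}h(u)-w\Big(\bigcup_{u\in K}Q_u\Big).
\]
We fix a set $K$ that maximizes $\net(K)$. This is a selection problem with shared costs, which is solved by one minimum cut computation \cite{Rhy70}. We have
\begin{equation}\label{eq:net}
\net(K)\ge\net(U')\ge w(B)-w(R).
\end{equation}
Let $n_K(y)$ be the number of points $u\in K$ with $p(u)\ge y$.

\begin{claim}\label{clm:decay}
For every $\theta>0$, we have $\theta\cdot n_K(\theta/4)\le2^{14}\lambda(\theta)$.
\end{claim}
\begin{proof}
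We first show that, for every $y>0$,
\begin{equation}\label{eq:rec}
n_K(2y)\le n_K(y)/8+2\,n_B(y/8).
\end{equation}
Let $S=\{u\in K:p(u)\ge y,\ h(u)<y/8\}$. Call a point \emph{protected} if it equals $v$ or $\pa(v)$ for some $v$ with $h(v)\ge y/8$. By Observation~\ref{obs:prize}, at most $2n_B(y/8)$ points are protected.

Let $u\in K$ be unprotected with $p(u)\ge2y$, so that $u\in S$. Apart from $Q_u$, only paths $Q_v$ with $\pa(v)=u$ use edges of $P_u$. If such a point $v$ is in $K\setminus S$, then $h(v)<y/8$, and so $p(v)<y$. Its path then uses an initial segment of $P_u$ of weight less than $y$. Hence removing $S$ from $K$ frees edges of $P_u$ of weight at least $y$.

The removal therefore saves at least $y\,(n_K(2y)-2n_B(y/8))$, and loses prizes of at most $(y/8)\,n_K(y)$. The maximality of $\net(K)$ gives \eqref{eq:rec}.

Since $n_K$ is bounded, iterating \eqref{eq:rec} gives
\[
n_K(\theta/4)\le2\sum_{j\ge0}8^{-j}\,n_B(\theta/2^{j+6}).
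\]
An edge $e$ is counted for those $j\ge0$ with $2^{-j}\le64\,w(e)/\theta$. It contributes at most
\[
\tfrac{16}{7}\min\{1,(64\,w(e)/\theta)^3\}\le2^{14}\min\{1,(w(e)/\theta)^2\}=2^{14}\varphi(w(e),\theta)/\theta.\qedhere
\]
\end{proof}

\subsubsection*{Assigning the paths to bands}

Let $K_m=\{u\in K:\theta_m\le p(u)<\theta_{m+1}\}$, and let $D_m=\bigcup_{u\in K_m}Q_u$. Mark the points $u$ and $\pa(u)$ for all $u\in K_m$. Then $D_m$ is a forest whose leaves are all marked. We obtain $C_m$ by suppressing its unmarked vertices of degree two. Every component of $C_m$ meets $U$, and $C_m$ connects $u$ to $\pa(u)$ for each $u\in K_m$. Also $w(C_m)\le w(D_m)$. There are at most $2|K_m|$ marked points, and no more unmarked ones remain, so
\begin{equation}\label{eq:size}
|C_m|\le4|K_m|\le4\,n_K(\theta_m).
\end{equation}

\begin{claim}\label{clm:dup}
$\sum_mw(D_m)\le w\big(\bigcup_{u\in K}Q_u\big)+2\sum_m\theta_m\,n_K(\theta_m)$.
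\end{claim}
\begin{proof}
Fix $v\in U'$. Each $D_m$ uses an initial segment of $P_v$, of weight less than $\theta_{m+1}$. Among the indices $m$ for which this segment is nonempty, we charge the largest to the first term on the right. For any other such $m$, we have $v\in\{u,\pa(u)\}$ for some $u\in K$ with $p(u)\ge\theta_{m+1}$. For a fixed $m$, at most $2n_K(\theta_{m+1})$ points $v$ have this property.
\end{proof}

We call $u\in K_m$ \emph{useful} if $h(u)\ge\theta_m$ and $4p(u)<\theta_{m+1}$.

\begin{claim}\label{clm:drop}
In band $m$, there is a set $Z$ that is redundant for $C_m$ and has weight at least the total prize of the useful points of $K_m$.
\end{claim}
\begin{proof}
Write $A=\theta_{m+1}$. Let $L$ contain a \emph{link} $(u,\pa(u))$ of weight zero for each useful $u\in K_m$. By Observation~\ref{obs:prize}, such a point has $h(u)<A$, and its link lies inside an $A$-cluster. Take a minimum spanning forest of $B_{<A}\cup L$, and let $Z$ be the set of edges of $B_{<A}$ that it omits. This forest has as many edges as $B_{<A}$, so $|Z|\le|L|$.

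Let $0<\theta\le A$. By (F1), the number of edges of $Z$ of weight at least $\theta$ equals the number of $\theta$-clusters minus the number of components of $B_{<\theta}\cup L$. The first point of such a component is first in its $\theta$-cluster. It has no link to a parent, since that parent would precede it. By Observation~\ref{obs:prize},
\[
|\{e\in Z:w(e)\ge\theta\}|\ \ge\ |\{u\in K_m\text{ useful}:h(u)\ge\theta\}|.
\]
Integrating over $\theta$ gives the bound on $w(Z)$. For $\theta=\theta_m$ the right-hand side is $|L|$, so all edges of $Z$ lie in band $m$. Finally, the forest connects the ends of each edge of $Z$, and $C_m$ connects the ends of each link. So $Z$ is redundant for $C_m$.
\end{proof}

We now complete the proof. A point $u\in K_m$ that is not useful has either $h(u)<\theta_m$, or $p(u)\ge\theta_{m+1}/4$ and $h(u)<4\theta_{m+1}$. The prizes of all such points sum to at most $5\sum_m\theta_m\,n_K(\theta_m/4)$. Together with \eqref{eq:size} and Claims~\ref{clm:dup} and \ref{clm:drop}, this gives
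\[
\sum_m\big(\gain_m(C_m)-\theta_m|C_m|\big)\ \ge\ \net(K)-11\sum_m\theta_m\,n_K(\theta_m/4).
\]
Theorem~\ref{thm:decomp} follows from \eqref{eq:net} and Claim~\ref{clm:decay}.

\section{An $\Omega(n)$ Lower Bound for Worst-Case Recourse}\label{sec:worst}

This section proves Theorem~\ref{thm:worst}. The instance has two near-optimal solutions, and every solution halfway between them is expensive.

We use the existence of bipartite expanders (see \cite{HLW06}). There are constants $\Delta$ and $0<\gamma\le1$ such that, for infinitely many $N$, some $\Delta$-regular bipartite graph with sides $X,Y$ of size $N$ has the following property: every set $A$ of at most $N/2$ vertices on one side has at least $(1+\gamma)|A|$ neighbors. Write $\partial A$ for the set of neighbors of $A$. Then every $A\subseteq X$ satisfies
\begin{equation}\label{eq:exp}
|\partial A|\ge|A|+\tfrac\gamma2\min\{|A|,N-|A|\}.
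\end{equation}
For $|A|>N/2$, this follows by applying the property to $Y\setminus\partial A$. That set has at most $N-|A|$ vertices by regularity, and its neighbors avoid $A$.

Let $\delta=\gamma/16$, $p=\lceil\delta N\rceil$ and $\eps_0=\gamma\delta/(4\Delta+16)$, and let $N$ be large. The metric has the following $O(N)$ points:
\begin{itemize}
\item the vertices of $X\cup Y$, and a root $z$ at distance $1$ from all of them;
\item an \emph{edge point} for each edge of the expander, at distance $1$ from its two ends;
\item a \emph{pendant point} for each vertex of $Y$ and for $p$ vertices of $X$, at distance $1$ from that vertex.
\end{itemize}
All other distances are $2$. The first stage inserts $z$, the edge points and the pendant points of $X$. The second stage inserts the pendant points of $Y$. From now on we consider only the end of the first stage and later times.

For a tree $H$ containing $T$, let $A=X\setminus V(H)$, and define the \emph{excess} of $H$ as $\xi=w(H)-(|T|-1)-N$.

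\begin{observation}\label{obs:excess}
Let $p_A$ be the number of pendant points of vertices of $A$. Then $\xi\ge|\partial A|-|A|+p_A$. After the second stage, also $\xi\ge N-|A|$.
\end{observation}
\begin{proof}
Root $H$ at $z$. Every other vertex pays at least $1$ for its parent edge, and a terminal pays $2$ if $H$ has no point at distance $1$ from it. The vertices of $X$ pay at least $N-|A|$. Each $y\in\partial A$ either is in $H$ or has an edge point that pays $2$. The pendant points of $A$ pay $2$. After the second stage, each $y\in Y$ either is in $H$ or has a pendant point that pays $2$.
\end{proof}

Connecting the terminals through $X$ gives excess $0$ at the end of the first stage. Connecting them through $Y$ gives excess $p$ at all times considered. In particular, the optimum is at most $(\Delta+4)N$. So the tree of a $(1+\eps_0)$-competitive algorithm has $\xi\le\gamma\delta N/4$ at the end of the first stage, and $\xi\le p+\gamma\delta N/4<\gamma N/8$ throughout.

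By \eqref{eq:exp} and Observation~\ref{obs:excess}, $|A|$ never lies in $[N/4,3N/4]$. Suppose that $|A|>3N/4$ at the end of the first stage, and put $j=N-|A|$. Then
\[
\xi\ge\gamma j/2+\max\{0,p-j\}\ge\gamma p/2>\gamma\delta N/4,
\]
a contradiction. So $|A|<N/4$ at that time. After the second stage, $N-|A|\le\xi<N/4$. Hence some single insertion takes $|A|$ from below $N/4$ to above $3N/4$. More than $N/2$ vertices leave the tree at that insertion, so at least $N/4$ edges are removed. This proves Theorem~\ref{thm:worst}.

\appendix
\section{Proof of Lemma~\ref{lem:backbone}}\label{apd}

There are at most $t$ attachments and $t$ detachments, and at most $(s-1)t$ exchanges are made by evictions. We show that there are at most $(s+2)t$ swaps. The argument uses the sum of the logarithms of the edge weights, as in \cite{GGK16,GK14}. It applies to every finite prefix of the operations, so it also shows that Step 1 terminates.

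For the analysis, we extend the prefix by detaching leaves until $U$ is empty. We treat each maximal period in which $U$ is nonempty separately. A \emph{stay} is a point together with a maximal time interval during which it belongs to $U$. Suppose the period has $k$ stays. Each stay $\sigma$ but the first to begin is attached by an edge of some weight $a(\sigma)$. Each stay $\sigma$ but the last to end is detached with an edge of some weight $r(\sigma)$.

The quantity $\sum_{e\in B}\log_2w(e)$ is zero at both ends of the period. A swap lowers it by more than $1$, and an exchange made by an eviction raises it by at most $1$. So the number of swaps is at most
\[
(s-1)k+\sum_\sigma\log_2a(\sigma)-\sum_\sigma\log_2r(\sigma).
\]
Since there are at most $t$ stays over all periods, it suffices to show that the difference of the two sums is at most $3k$.

Join each stay $\sigma$, by an edge of weight $r(\sigma)$, to the stay from which it is detached. Each such edge leads to a stay that ends later, so these edges form a tree $M$ on the $k$ stays. Adjacent stays overlap in time. By the triangle inequality, the distance in $M$ between two stays is at least the distance between their points.

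\begin{observation}\label{obs:stay}
If $\sigma'$ begins before $\sigma$, then $a(\sigma)\le\dist_M(\sigma,\sigma')$.
\end{observation}
\begin{proof}
Walk in $M$ from $\sigma$ to $\sigma'$, and let $\sigma''$ be the first stay met that begins before $\sigma$. It overlaps the previous stay of the walk, which begins no earlier than $\sigma$. So $\sigma''$ is in $U$ when $\sigma$ begins. Since $\sigma$ is attached to its nearest point, $a(\sigma)\le\dist_M(\sigma,\sigma'')\le\dist_M(\sigma,\sigma')$.
\end{proof}

Fix $\theta>0$. By Observation~\ref{obs:stay}, the first stay and the stays with $a(\sigma)>\theta$ are pairwise more than $\theta$ apart in $M$. Delete from $M$ the edges of weight more than $\theta$. A remaining component of weight $W$ has an Euler tour of length $2W$, so it contains at most $1+2W/\theta$ of these stays. Therefore
\[
|\{\sigma:a(\sigma)>\theta\}|-|\{\sigma:r(\sigma)>\theta\}|\ \le\ \frac2\theta\sum_{\sigma:\,r(\sigma)\le\theta}r(\sigma).
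\]
We integrate both sides against $d\theta/\theta$. There are $k-1$ values $a(\sigma)$ and $k-1$ values $r(\sigma)$, so the left side gives $\sum_\sigma\ln a(\sigma)-\sum_\sigma\ln r(\sigma)$. The right side gives $2(k-1)$. Since $2/\ln2<3$, the lemma follows.

\end{document}
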